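# Reasonable bounds in the polynomial Szemerédi theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_1=0,P_2,\dots,P_t$ be distinct integer polynomials with zero constant term or, more generally, distinct jointly intersective polynomials. We prove that a subset of $\{1,\dots,N\}$ with no nontrivial progression $x+P_1(y),\dots,x+P_t(y)$ has size
$$O\big(N\exp(-(\log\log\log\log N)^c)\big).$$
The proof uses the algebraic relations of the progression to replace it, on every nilmanifold, by one fixed linear pattern in higher dimension.

## 1. Introduction

Polynomials $P_1,\dots,P_t\in\mathbb Z[y]$ are *jointly intersective* if they have a common root modulo every positive integer. This holds in particular when all constant terms vanish. Normalise $P_1=0$, and let $r_P(N)$ be the largest size of a subset of $[N]$ that contains no progression
$$x+P_1(y),\ \dots,\ x+P_t(y)\qquad (x\in\mathbb Z,\ y\in\mathbb N) \tag{1.1}$$
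with distinct terms.

Bergelson and Leibman [BL] proved that $r_P(N)=o(N)$ for distinct polynomials with zero constant term. Bergelson, Leibman and Lesigne [BLL2] extended this to jointly intersective polynomials. That condition is necessary, as the multiples of a suitable integer show. These proofs give no rate of decay, and Gowers [Go2, Problem 11.4] asked for quantitative bounds.

### Previous results

Bounds for linear patterns go back to Roth and Gowers [Go1]; see also [LSS2]. Two-point patterns were treated by Sárközy [Sa] and Lucier [Lu]. For longer nonlinear patterns in the integers, the known cases are as follows.

* **Distinct degrees, zero constant terms.** Following Peluse–Prendiville [PP] and Peluse [Pe], Shao and Wang [SW] proved $r_P(N)\ll N(\log N)^{-c}$.
* **Multiples of one polynomial with zero constant term.** Following Prendiville [Pr2] and Peluse–Sah–Sawhney [PSS], Altman and Sawhney [AS] proved $r_P(N)\ll N(\log\log\log N)^{-c}$, with better bounds in subcases.
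* **The pattern $x,x+y,x+2y,x+y^3$.** In October 2026, Bychawski, Głowacki and Spyrydonov [BGS] proved $r_P(N)\ll N\exp(-(\log\log\log N)^c)$. They note that $y^3$ can be replaced by other polynomials of degree at least 3, and describe $x,x+y,x+2y,x+y^2$ as out of reach.

In prime fields, the bounds of [AS] cover the *transferable* patterns. This class also excludes $x,x+y,x+2y,x+y^2$.

### The new result

Write $\exp_4$ and $\log_4$ for the fourfold iterates of $\exp$ and $\log$.

**Theorem 1.** *Let $t\ge2$, and let $P_1=0,P_2,\dots,P_t\in\mathbb Z[y]$ be distinct and jointly intersective. There is $C=C(P)$ such that, if $0<\delta\le 1/10$ and*
$$N\ge \exp_4\big(\log^C(1/\delta)\big),$$
*then every $A\subseteq[N]$ with $|A|\ge\delta N$ contains a progression (1.1) with distinct terms. Consequently, for some $c=c(P)>0$,*
$$r_P(N)\ll_P N\exp\big(-(\log_4N)^c\big).$$

To my knowledge, this is the first quantitative bound valid for all polynomial progressions in the integers. There is no restriction on degrees, leading coefficients or algebraic relations. In the special cases listed above, the earlier bounds remain stronger.

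Theorem 1 immediately gives the same density bound in $\mathbb Z/N\mathbb Z$. It also bounds the polynomial van der Waerden number for $r\ge10$ colours by $\exp_4(\log^C r)$.

### Method and credits

The starting point is Kuca's principle [Ku] that the distribution of a polynomial progression on a nilmanifold is governed by its *algebraic relations*
$$\sum_iQ_i(x+P_i(y))=0.$$
Kuca identifies this distribution with Haar measure for a "Leibman group" when the relations are spanned by homogeneous ones. He also shows that his description fails otherwise.

We keep all the relations and regard them as linear equations in a higher-dimensional space. Let $\nu(n)=(n,n^2,\dots,n^s)$ and
$$W=\operatorname{span}\big\{\big(\nu(x+P_1(y)),\dots,\nu(x+P_t(y))\big):x,y\in\mathbb R\big\}\subseteq(\mathbb R^s)^t. \tag{1.2}$$
The annihilator of $W$ is the space of relations of degree at most $s$ without constant terms. Related spans occur in the study of Weyl systems [BLL1].

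Unlike (1.1), the pattern $W$ is invariant under dilation, so a density increment argument applies to it (Section 3). The main new step, in Section 4, transfers this to a lower bound on Leibman nilmanifolds that is *independent of the nilmanifold*. Sections 5 and 6 return to the integers.

Several other ideas are borrowed:

* The factorisation argument follows Green and Tao [GT2]. Working in the Lie algebra follows Altman [Al].
* Comparison with a linear model appears in [AS].
* Section 3 adapts the strategy of [GT1, LSS2] to matrix patterns, whose four-point case was studied by Prendiville [Pr1].
* The truncated energy increment is in the style of Trevisan, Tulsiani and Vadhan [TTV].

## 2. Notation and quoted results

Write $[L]=\{1,\dots,\lfloor L\rfloor\}$ and $[\pm L]=\mathbb Z\cap[-L,L]$. For $\theta\in\mathbb R$, let $\|\theta\|$ be the distance to $\mathbb Z$. Put $d=\max_i\deg P_i$. We assume $t\ge3$, appending $2P_2$ if necessary.

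Constants $C,c$ and implied constants may change between occurrences. They depend only on the fixed pattern and on the degrees of the nilsequences, which are themselves bounded in terms of the pattern.

### Two consequences of intersectivity

For each $q\in\mathbb N$, fix $0\le y_q<q$ with $q\mid P_i(y_q)$ for all $i$.

The $P_i$ have a nonconstant common factor $P_*\in\mathbb Q[y]$. Otherwise some $\mathbb Z[y]$-combination of them would be a nonzero integer, and this integer would be divisible by every $q$. In particular, $P_i-P_j$ is nonconstant for $i\ne j$.

Let $\lambda:\mathbb R[y]\to\mathbb R$ send a polynomial to the constant term of its remainder modulo $P_*$. This functional is defined over $\mathbb Q$ and satisfies $\lambda(1)=1$. Applied in the variable $y$, it gives
$$\lambda\big(\Phi(x+P_i(y))\big)=\Phi(x) \tag{2.1}$$
for every polynomial $\Phi$, possibly vector-valued. When all constant terms vanish, one may take $y_q=0$ and let $\lambda$ be evaluation at $0$.

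### Nilsequences

We use the standard definitions of filtered nilmanifolds, Mal'cev bases, complexity and metrics from [GT2, Len]. All nilpotent Lie groups are connected and simply connected.

The Mal'cev basis identifies the Lie algebra $\mathfrak g$ with $\mathbb R^{\dim G}$, with sup norm $|\cdot|$. The filtration $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\dots\supseteq\mathfrak g_{s+1}=0$ consists of coordinate subspaces. The polynomial sequences are the maps $n\mapsto e^{v(n)}$ with $v$ in
$$\mathfrak p=\Big\{v(n)=\sum_{j=0}^sv_jn^j:\ v_j\in\mathfrak g_j\Big\}.$$
This is a nilpotent Lie algebra under the pointwise bracket. We write $*$ for its Baker–Campbell–Hausdorff product.

Let $\mathcal N_s(M)$ be the class of functions $n\mapsto F(e^{v(n)}\Gamma)$, where:

* $G/\Gamma$ has degree at most $s$, and dimension and complexity at most $M$;
* $v\in\mathfrak p$;
* $F:G/\Gamma\to[-1,1]$ has Lipschitz constant at most $M$.

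This class is invariant under real affine changes of the variable $n$. Taking products of nilmanifolds gives
$$\theta(\psi_1+b\psi_2)\in\mathcal N_s(M_1+M_2) \tag{2.2}$$
whenever $\psi_i\in\mathcal N_s(M_i)$, $|b|\le1$, and $\theta:\mathbb R\to[-1,1]$ is 1-Lipschitz.

For $B\ge M\ge10$, we write $\operatorname{poly}(B)$ for a quantity bounded by $B^{M^{O(1)}}$. A rational subspace has *height* at most $B$ if it is spanned by integer vectors of sup norm at most $B$.

We use the following standard facts when the dimension and complexity are $O(M)$. See [GT2, Appendix A] and, for the dependence on dimension, [Len, Appendix B].

**(N1)** There is a positive integer $b_0\le\operatorname{poly}(M)$ with $\exp(b_0\mathbb Z^{\dim G})\subseteq\Gamma$.

**(N2)** If $|X|\le B$, then $z\mapsto e^Xz$ is $\operatorname{poly}(B)$-Lipschitz on $G/\Gamma$. If $|X|\le1$, then $\operatorname{dist}(e^Xz,z)\le\operatorname{poly}(M)|X|$.

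**(N3)** Let $\mathfrak h$ be a rational subalgebra of height at most $B$. Put $H=\exp\mathfrak h$ and $\Gamma_H=H\cap\Gamma$. With the induced filtration, $H/\Gamma_H$ has a Mal'cev basis of complexity $\operatorname{poly}(B)$ whose vectors have rational coordinates of height $\operatorname{poly}(B)$. Its inclusion in $G/\Gamma$ is $\operatorname{poly}(B)$-Lipschitz. Every element of $H$ can be written as $e^X\gamma$, with $X\in\mathfrak h$, $|X|\le\operatorname{poly}(B)$ and $\gamma\in\Gamma_H$.

### Quoted theorems

**Theorem A** (Leng–Sah–Sawhney [LSS1, Theorem 1.2]). *Let $0<\varepsilon\le1/10$. If $f:[L]\to[-1,1]$ and $\|f\|_{U^{s+1}[L]}\ge\varepsilon$, then $\mathbb E_{[L]}f\psi\ge1/M_0$ for some $\psi\in\mathcal N_s(M_0)$, where $M_0=\exp(\log^C(1/\varepsilon))$.*

This real form follows by taking a real or imaginary part and normalising.

**Theorem B** (Green–Tao [GT2], with the bounds of Leng [Len]). *Let $H/\Gamma_H$ have degree $O(1)$, dimension $O(M)$ and complexity at most $B$. Let $h:\mathbb Z^2\to H$ be a polynomial sequence, and let $F$ have Lipschitz norm at most $B$. Suppose that*
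$$\Big|\mathbb E_{x\in[L],\,y\in[K]}F(h(x,y)\Gamma_H)-\int F\Big|\ge1/B.$$
*Then either $\min(L,K)\le\operatorname{poly}(B)$, or there is a nonzero horizontal character $\eta$ of size at most $\operatorname{poly}(B)$ such that the coefficient $\alpha_{ij}$ of $\binom xi\binom yj$ in $\eta\circ h$ satisfies*
$$\|\alpha_{ij}\|\le\operatorname{poly}(B)L^{-i}K^{-j}\qquad\text{for }(i,j)\ne(0,0).$$

The main theorem of [Len] gives a stronger conclusion when $F$ is a vertical character of nonzero frequency. The form above follows by the usual reduction. Subtract the mean, approximate by $\operatorname{poly}(B)$ vertical characters [Len, Appendix A], and pigeonhole. If the resulting frequency is zero, quotient by the last nontrivial term of the lower central series and repeat. There are $O(1)$ repetitions.

For finitely supported $f:\mathbb Z\to\mathbb R$ and finite sets $I_l\subset\mathbb Z$, put
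$$\|f\|_{I_1,\dots,I_m}^{2^m}=\sum_x\ \mathbb E_{n_l^0,n_l^1\in I_l\ (1\le l\le m)}\prod_{\omega\in\{0,1\}^m}f(x+n_1^{\omega_1}+\dots+n_m^{\omega_m}).$$

**Theorem C** (Kravitz–Kuca–Leng [KKL, Theorem 1.6]). *There are $m\ge t-1$ and $C$, depending only on $t$ and $d$, with the following property. Let $R_1=0,R_2,\dots,R_t\in\mathbb Z[y]$ have degree at most $d$, coefficients bounded by $Z$, and nonconstant pairwise differences. Suppose that $C\varepsilon^{-C}\le K\le(L/Z)^{1/d}$. If $f_i:\mathbb Z\to[-1,1]$ are supported on $[L]$ and*
$$\Big|\sum_x\mathbb E_{y\in[K]}\prod_if_i(x+R_i(y))\Big|\ge\varepsilon L,$$
*then for each $i$ we have $\|f_i\|_{I_1,\dots,I_m}^{2^m}\ge C^{-1}\varepsilon^CL$. Here each $I_l$ has the form $\beta\cdot[\pm K^e]$, where $\beta y^e$ is the leading term of $R_i-R_j$ for some $j\ne i$.*

It is essential below that the lower bound in Theorem C does not depend on $Z$.

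**Theorem D** (Schmidt; see [LSS2, Proposition 2.2]). *For real numbers $\theta_1,\dots,\theta_n$ and $j\ge1$,*
$$\min_{1\le q\le R}\max_i\|q^j\theta_i\|\ll_j nR^{-c_j/n^2}.$$

**Theorem E** (L. Green; see [Lei]). *If $g\in H$ and $\eta(g)\notin\mathbb Z$ for every nonzero horizontal character $\eta$, then $(g^n\Gamma_H)_{n\ge1}$ is equidistributed in $H/\Gamma_H$.*

## 3. Linear patterns in higher dimension

Call a rational subspace $Y\subseteq(\mathbb R^k)^t$ *nondegenerate* if it contains the diagonal and $u\mapsto(u_i,u_j)$ maps $Y$ onto $\mathbb R^{2k}$ whenever $i\ne j$.

**Theorem 3.1.** *Let $Y$ be nondegenerate, and let $\Delta$ be a nonzero polynomial function on $Y$. There is $C=C(Y,\Delta)$ with the following property. If $0<\delta\le1/10$, $R\ge\exp\exp(\log^C(1/\delta))$ is an integer, and $S\subseteq[R]^k$ has density at least $\delta$, then some $u\in Y\cap S^t$ has $\Delta(u)\ne0$.*

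A *cube* of side $R'$ is a set $a+q[R']^k$ with $a\in\mathbb Z^k$ and $q,R'\in\mathbb N$. We first prove a multidimensional variant of [LSS2, Lemma 2.1].

**Lemma 3.2.** *Let $M\ge10$, let $\psi\in\mathcal N_s(M)$, let $\iota:\mathbb Z^k\to\mathbb Z$ be linear, and let $\phi:[R]^k\to[-1,1]$. If $R\ge\exp(M^C)$, there is a cube $Q\subseteq[R]^k$ of side at least $R^{M^{-C}}$ on which $\psi\circ\iota$ is within $1/M$ of a constant, and*
$$\mathbb E_Q\phi\ge\mathbb E_{[R]^k}\phi-1/M.$$

*Proof.* First let $v$ be a polynomial map of degree $O(1)$ from $\mathbb R^k$ to a coordinate space of dimension at most $M$. We claim that there is a cube $a+q[R']^k\subseteq[R]^k$, with $R'\ge R^{M^{-O(1)}}$, on which the mean of $\phi$ drops by at most $O(1/R')$ and
$$v(a+qn)=v_0+v_1(n)+v_2(n). \tag{3.1}$$
Here $v_0$ is constant with $|v_0|\le1$, the polynomial $v_1$ has integer coefficients, and the polynomial $v_2$ is $O(1/R')$ on $[R']^k$. Both polynomials have degree $O(1)$.

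Let $j=\deg v\ge1$, and apply Theorem D to the $O(M)$ coefficients $\theta$ of degree $j$. With $R_1=\lfloor R^{c/M^2}\rfloor\le R^{1/4}$, we obtain $q\le R^{1/2}$ such that $\|q^j\theta\|\le R_1^{-j-1}$ for all of them.

Disjoint cubes $a+q[R_1]^k$ tile all but a proportion $O(R^{-1/4})$ of $[R]^k$. Choose one on which the mean of $\phi$ is largest. The degree $j$ part of $v(a+qn)$ is an integer polynomial plus a polynomial that is $O(1/R_1)$ on $[R_1]^k$. Remove this part and repeat with what remains. Finally, reduce the constant term modulo 1. This proves the claim.

Now suppose that, on the current cube and after rescaling, $\psi\circ\iota$ is approximated by $F_j(e^{v(n)}\Gamma)$. Here $v$ is a $\mathfrak g_j$-valued polynomial of degree $O(1)$, and $F_j$ is $\operatorname{poly}(M)$-Lipschitz. For $j=1$ this holds exactly.

Apply the claim to $v/b_0$ in $\mathfrak g_j$. On the new cube we have $v=v_0+v_1+v_2$, with $|v_0|\le b_0$, $e^{v_1(n)}\in\Gamma$ and $|v_2(n)|\ll b_0/R'$. Define $v'$ by
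$$e^v=e^{v_0}e^{v_2}e^{v'}e^{v_1}.$$
By Baker–Campbell–Hausdorff, $v'$ is a $\mathfrak g_{j+1}$-valued polynomial of degree $O(1)$. Put $F_{j+1}(z)=F_j(e^{v_0}z)$. By (N2), this function is $\operatorname{poly}(M)$-Lipschitz, and
$$|F_j(e^{v(n)}\Gamma)-F_{j+1}(e^{v'(n)}\Gamma)|\le\operatorname{poly}(M)/R'.$$

After $s$ steps the approximant is constant. All side lengths are at least $R^{M^{-O(1)}}$, so the accumulated errors are at most $1/M$ if $C$ is large enough. ∎

*Proof of Theorem 3.1.* For functions supported on $[R]^k$, put
$$T(f_1,\dots,f_t)=R^{-\dim Y}\sum_{u\in Y\cap\mathbb Z^{kt}}\prod_if_i(u_i),$$
and write $T(f)=T(f,\dots,f)$. Unlabelled averages in this proof are over $[R]^k$. Since $Y$ is rational and contains the diagonal, counting lattice points gives
$$T(1_{[R]^k})\gg1,\qquad |T(f_1,\dots,f_t)|\ll\mathbb E|f_i|\prod_{j\ne i}\|f_j\|_\infty. \tag{3.2}$$

**Gowers norm control.** Choose a prime $p\asymp R$ exceeding a large constant multiple of $R$. Let $Y_p$ be the reduction of $Y\cap\mathbb Z^{kt}$ modulo $p$. Since $Y$ is defined by fixed integer equations, a point of $[R]^{kt}$ lies in $Y$ exactly when its reduction lies in $Y_p$. Thus $T$ is $(p/R)^{\dim Y}$ times an average over $Y_p$.

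Fix $i$. For each $j\ne i$, nondegeneracy supplies a linear map $\pi_j:\mathbb F_p^k\to Y_p$ with $(\pi_jh)_i=h$ and $(\pi_jh)_j=0$. Replace $u$ by $u+\sum_{j\ne i}\pi_jh_j$ and average over the $h_j$. The argument of $f_i$ becomes $u_i+\sum_jh_j$, while the argument of $f_j$ is independent of $h_j$. Applying Cauchy–Schwarz $t-1$ times gives, for 1-bounded functions,
$$|T(f_1,\dots,f_t)|\ll\|f_i\|_{U^{t-1}(\mathbb F_p^k)}. \tag{3.3}$$

The map $\iota(n)=\sum_ln_l(2R)^{l-1}$ is a Freiman 2-isomorphism from $[R]^k$ onto a subset of $[(2R)^k]$. Reduction modulo $p$ is also a Freiman 2-isomorphism on $[R]^k$. Both maps therefore preserve unnormalised Gowers sums. Hence Theorem A applies to the norm in (3.3), and yields correlation with a function $\psi\circ\iota$, where $\psi$ has degree $t-2$.

**The dichotomy.** Let $S$ have density $\alpha\ge\delta$. Choose a small constant $c_1$, then a much smaller constant $c_2$, and put
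$$\beta=\min(1,(1+c_1)\alpha),\quad \varepsilon=c_2\delta^t,\quad M_0=\exp(\log^C(1/\varepsilon)),\quad M=10M_0^3.$$
Suppose that $R\ge\exp(M^C)$, and that $S$ has density at most $\beta$ on every subcube of side at least $R^{M^{-C}}$. We show that $T(1_S)\gg\delta^t$.

Start with $f=0$. While $\|1_S-f\|_{U^{t-1}(\mathbb F_p^k)}\ge\varepsilon$, choose $\psi\in\mathcal N_{t-2}(M_0)$ with $\mathbb E(1_S-f)(\psi\circ\iota)\ge1/M_0$. Set $f'=f+(\psi\circ\iota)/M_0$ on $[R]^k$, so that
$$\mathbb E(1_S-f')^2\le\mathbb E(1_S-f)^2-M_0^{-2}.$$
Replace $f$ by the truncation $f''$ of $f'$ to $[0,\beta]$. Pointwise,
$$(1_S-f'')^2\le(1_S-f')^2+2\phi,\qquad\text{where }\phi=(f'-\beta)_+(1_S-\beta).$$

During the first $\lceil3M_0^2\rceil$ steps, (2.2) shows that $(f'-\beta)_+$ is a nonnegative member of $\mathcal N_{t-2}(M)$ composed with $\iota$. Apply Lemma 3.2 to this function and to $\phi$. On the resulting cube, the density assumption gives $\mathbb E_Q\phi\le1/M$. Hence $\mathbb E\phi\le2/M$.

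Each such step therefore decreases $\mathbb E(1_S-f)^2$ by at least $M_0^{-2}/2$, so the process stops within $2M_0^2$ steps. We obtain $0\le f\le\beta$ with $\|1_S-f\|_{U^{t-1}}<\varepsilon$.

It follows that $\mathbb Ef=\alpha+O(\varepsilon)$, and so $\mathbb E|\beta-f|\le2c_1\beta$. Telescoping with (3.2) and (3.3) now gives
$$T(1_S)\ge\beta^tT(1_{[R]^k})-O(c_1\beta^t)-O(\varepsilon)\gg\delta^t.$$

**Iteration.** If the density assumption fails, pass to the offending cube and rescale it. The density increases by a factor of at least $1+c_1$, so this happens $O(\log(1/\delta))$ times. Since $\log M\le\log^{O(1)}(1/\delta)$, the hypothesis on $R$ keeps every side length above $\exp(M^C)$.

In the final cube $a+q[R']^k$, the set $S$ has $\gg\delta^t(R')^{\dim Y}$ configurations. The map $u\mapsto(a,\dots,a)+qu$ is an affine bijection of $Y$, so the pullback of $\Delta$ is nonzero and has the same degree. By the Schwartz–Zippel bound, it vanishes at $O((R')^{\dim Y-1})$ of these configurations. Some configuration therefore has $\Delta\ne0$. ∎

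## 4. A lower bound independent of the nilmanifold

Fix $s\ge1$, and define $W$ by (1.2).

**Lemma 4.1.** *The space $W$ is nondegenerate.*

*Proof.* The span of the values of a polynomial map equals the span of its coefficients. Thus $W$ is rational. Moreover, applying $\lambda$ to the generating vector in (1.2) gives an element of $W$. By (2.1), this element is $(\nu(x),\dots,\nu(x))$, and these vectors span the diagonal.

Suppose that a linear functional annihilates the projection of $W$ to coordinates $i\ne j$. It gives polynomials $Q_i,Q_j$ without constant terms such that
$$Q_i(x)+Q_j(x+P_j(y)-P_i(y))=0.$$
Since $P_j-P_i$ is nonconstant, $Q_j$ is constant. Hence $Q_j=Q_i=0$. ∎

Let $G/\Gamma$ be a filtered nilmanifold of degree at most $s$. For $v\in\mathfrak p$, put
$$v^P(x,y)=\big(v(x+P_1(y)),\dots,v(x+P_t(y))\big)\in\mathfrak g^t.$$
For a rational subalgebra $\mathfrak h\subseteq\mathfrak g^t$, define
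$$V(\mathfrak h)=\{v\in\mathfrak p: v^P(x,y)\in\mathfrak h\text{ for all }x,y\in\mathbb R\},$$
$$\mathfrak d(\mathfrak h)=\{X\in\mathfrak g:(X,\dots,X)\in\mathfrak h\}.$$
Let $\mathfrak h^\circ\subseteq\mathfrak h$ be the subalgebra generated by all $v^P(x,y)$ with $v\in V(\mathfrak h)$. Call $\mathfrak h$ a *Leibman algebra* if $\mathfrak h^\circ=\mathfrak h$.

We record three properties.

**(L1)** The space $V(\mathfrak h)$ is a rational subalgebra of $\mathfrak p$, invariant under translations of $n$. It contains the constants in $\mathfrak d(\mathfrak h)$, and all its members take values in $\mathfrak d(\mathfrak h)$. For the last assertion, apply $\lambda$ to $v^P(x,y)$ and use (2.1).

**(L2)** The algebra $\mathfrak h^\circ$ is rational, and $V(\mathfrak h^\circ)=V(\mathfrak h)$. Hence $\mathfrak h^\circ$ is a Leibman algebra.

**(L3)** Suppose that $G/\Gamma$ has dimension and complexity at most $M$, and that $\mathfrak h$ has height at most $B$. Then $V(\mathfrak h)$, $\mathfrak d(\mathfrak h)$ and $\mathfrak h^\circ$ have height at most $\operatorname{poly}(B)$.

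For the first two spaces, (L3) is Cramer's rule in dimension $O(M)$. The third is spanned by brackets of length at most $s$ of the coefficients of $v^P$, as $v$ runs through a basis of $V(\mathfrak h)$. The structure constants have a common denominator at most $\operatorname{poly}(M)$, so the bound follows.

**Theorem 4.2.** *There is $C=C(P,s)$ with the following property. Let $\mathfrak h$ be a Leibman algebra, put $H=\exp\mathfrak h$, and let $\mu$ be the Haar probability measure of $H/\Gamma_H\subseteq(G/\Gamma)^t$. Let $0<\delta\le1/10$. If $F:G/\Gamma\to[0,1]$ is continuous and $\int F(z_1)\,d\mu\ge\delta$, then*
$$\int F(z_1)\cdots F(z_t)\,d\mu\ \ge\ \kappa(\delta):=\exp\big(-\exp(\log^C(1/\delta))\big).$$

*Proof.* Write $V=V(\mathfrak h)$, $\mathfrak d=\mathfrak d(\mathfrak h)$ and $D=\exp\mathfrak d$. By (L1) and the Leibman property,
$$\operatorname{diag}\mathfrak d\subseteq\mathfrak h\subseteq\mathfrak d^t.$$
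The first marginal of $\mu$ is therefore a $D$-invariant probability measure on $D/\Gamma_D$, so it is Haar measure. Thus $\int_{D/\Gamma_D}F\ge\delta$.

**Generators of $\mathfrak h$.** For $b\in\mathbb R^s$ and $v=\sum v_ln^l\in V$, put $\langle b,v\rangle=\sum_{l=1}^sb_lv_l\in\mathfrak d$. For $w=(w_1,\dots,w_t)\in W$, put $\langle w,v\rangle=(\langle w_i,v\rangle)_{i}$. If $w$ is the generator in (1.2) corresponding to $(x,y)$, then
$$\langle w,v\rangle=v^P(x,y)-\operatorname{diag}v(0).$$
Consequently,
$$\mathfrak h\text{ is generated by }\operatorname{diag}\mathfrak d\text{ and the vectors }\langle w,v\rangle\quad(w\in W,\ v\in V). \tag{4.1}$$

**The linear model.** Let $r=\dim W$ and $k=rs$. Write points of $\mathbb R^k$ as $b=(b^1,\dots,b^r)$, with $b^j\in\mathbb R^s$. Define
$$Y=\{u\in(\mathbb R^k)^t:\ u^j:=(u_1^j,\dots,u_t^j)\in W\text{ for }1\le j\le r\}\cong W^r.$$
By Lemma 4.1, $Y$ is nondegenerate. Let $\Delta(u)$ be the determinant of $u^1,\dots,u^r$ in a fixed basis of $W$.

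Apply Theorem 3.1 with density $\delta/4$, and let $R$ be the least integer it allows. Put
$$\mathcal C=\{u\in Y\cap[R]^{kt}:\Delta(u)\ne0\}.$$
None of these objects depends on $G/\Gamma$.

**Mapping the model to the nilmanifold.** For $\omega=(X,v^{(1)},\dots,v^{(r)})\in\mathfrak d\times V^r$ and $b\in[R]^k$, define
$$\Theta_b(\omega)=X+\sum_{j=1}^r\langle b^j,v^{(j)}\rangle.$$
Each $\Theta_b$ is a linear map onto $\mathfrak d$. For $u\in\mathcal C$, put
$$\Theta_u(\omega)=(\Theta_{u_1}(\omega),\dots,\Theta_{u_t}(\omega))=\operatorname{diag}X+\sum_j\langle u^j,v^{(j)}\rangle\in\mathfrak h.$$
Every $w\in W$ can be written as $\sum_jc_ju^j$, because $\Delta(u)\ne0$. Taking $X=0$ and $v^{(j)}=c_jv$ shows that $\langle w,v\rangle$ lies in the image of $\Theta_u$. By (4.1), this image generates $\mathfrak h$.

A nonzero horizontal character, viewed as a functional on the Lie algebra, cannot vanish on a generating set. Its composition with $\Theta_b$ or $\Theta_u$, as appropriate, is therefore a nonzero linear functional of $\omega$. Such a functional takes integer values only on a null set.

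There are countably many horizontal characters. By Theorem E, we may therefore fix one $\omega$ such that:

* for every $b\in[R]^k$, the sequence $z_n(b)=e^{n\Theta_b(\omega)}\Gamma$ equidistributes in $D/\Gamma_D$;
* for every $u\in\mathcal C$, the sequence $(z_n(u_1),\dots,z_n(u_t))$ equidistributes in $H/\Gamma_H$.

**Averaging.** By the first property, the set of $n$ with $\mathbb E_bF(z_n(b))\ge\delta/2$ has lower density at least $\delta/2$. For each such $n$, the set $\{b:F(z_n(b))\ge\delta/4\}$ has density at least $\delta/4$ in $[R]^k$. Theorem 3.1 then gives
$$\sum_{u\in\mathcal C}\prod_iF(z_n(u_i))\ge(\delta/4)^t.$$
Averaging over $n$ and using the second property, we obtain
$$R^{kt}\int\prod_iF(z_i)\,d\mu\ge(\delta/2)(\delta/4)^t.$$
The bound on $R$ completes the proof. ∎

## 5. Counting progressions in a nilsequence

A *window* is a progression $Q=a+q[L]$, with $a\in\mathbb Z$, step $q\in\mathbb N$ and a specified real length $L\ge1$. Put
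$$Q^+=a+q[\pm2L],\qquad K=L^{1/(2d)},$$
and define
$$\Lambda_Q(f_1,\dots,f_t)=\mathbb E_{x\in Q}\ \mathbb E_{y\in y_q+q[K]}\prod_if_i(x+P_i(y)).$$
Write $\Lambda_Q(f)=\Lambda_Q(f,\dots,f)$.

The polynomials
$$R_i(y)=P_i(y_q+qy)/q \tag{5.1}$$
have integer coefficients of size $O(q^d)$. On $[K]$ their values are $O(q^dL^{1/2})$. Thus $\Lambda_Q$ involves only points of $Q^+$ once $L\ge(2q)^C$.

If $q\mid q'$ and $|\phi|\le1$, shifting the window gives
$$\mathbb E_{a'\in Q}\ \mathbb E_{a'+q'[L']}\phi=\mathbb E_Q\phi+O(q'L'/L). \tag{5.2}$$

**Proposition 5.1.** *Let $M\ge10$ and $E=\exp(M^C)$, with $C$ sufficiently large. Let $f\in\mathcal N_s(M)$ take values in $[0,1]$, and let $\phi:\mathbb Z\to[-1,1]$. Let $Q$ be a window with $L\ge(2q)^E$. Then there is a window $Q'$, with $2q'\le(2q)^E$ and $L'\ge L^{1/E}$, such that:*

1. *$\mathbb E_{Q'}\phi\ge\mathbb E_Q\phi-1/M$;*
2. *if $0<\delta\le1/10$ and $\mathbb E_{Q'}f\ge\delta+1/M$, then $\Lambda_{Q'}(f)\ge\kappa(\delta)-1/M$.*

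*Proof.* The nilmanifold $G/\Gamma$ underlying $f$ stays fixed throughout. Put $\tau=1/(2t^2M^2)$. At stage $j$ we maintain:

* a window $Q_j$ with step $q_j$ and length $L_j=L^{(4ds)^{-j}}$;
* a number $B_j\ge\max(2q_j,1/\tau)$;
* a Leibman algebra $\mathfrak h_j$ of height at most $B_j$ and dimension at most $tM-j$;
* an element $v^{(j)}\in V(\mathfrak h_j)$ and a $B_j$-Lipschitz function $F_j:G/\Gamma\to[0,1]$.

These data satisfy
$$|f(n)-F_j(e^{v^{(j)}(n)}\Gamma)|\le j\tau\quad(n\in Q_j^+),\qquad \mathbb E_{Q_j}\phi\ge\mathbb E_Q\phi-j\tau. \tag{5.3}$$

Start with $Q_0=Q$ and $\mathfrak h_0=(\mathfrak g^t)^\circ$, so that $V(\mathfrak h_0)=\mathfrak p$. Use the given representation of $f$, truncating its Lipschitz function to $[0,1]$. By (L3), we can take $B_0\le\operatorname{poly}(2qM)$.

Each step will give $B_{j+1}\le\operatorname{poly}(B_j)$. There are at most $tM$ steps, so
$$B_j\le(2q)^{\exp(M^{O(1)})}.$$
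We choose the constant in $E$ last. Then, at every stage, $L_j^{1/(4ds)}$ exceeds each of the quantities $\operatorname{poly}(B_j)$ occurring below. We now describe one step, dropping the index $j$.

**Step 1: test equidistribution.** Consider
$$h(x,y)=\exp v^P(a+qx,\,y_q+qy)\in H,\qquad (x,y)\in[L]\times[K].$$
This is a polynomial sequence for the filtration $\big(H\cap G_{\lceil l/d\rceil}^t\big)_l$, which has degree at most $ds$. Test it against the two functions $F(z_1)$ and $\prod_iF(z_i)$.

If both averages are within $\tau$ of their Haar integrals, stop. By (5.3), $\mathbb E_Qf$ and $\Lambda_Q(f)$ are then within $(t^2M+1)\tau\le1/M$ of these integrals. Theorem 4.2 gives conclusion 2, and (5.3) gives conclusion 1. This case always occurs if $\mathfrak h=0$.

Otherwise, (N3) and Theorem B give a nonzero horizontal character. View it as a linear functional $\eta:\mathfrak h\to\mathbb R$ vanishing on $[\mathfrak h,\mathfrak h]$. After multiplying by a positive integer of size $\operatorname{poly}(B)$, we may assume two things. First, $\eta$ is the restriction of an integer functional on $\mathfrak g^t$ with coefficients at most $\operatorname{poly}(B)$. Second, the coefficient $\alpha_{il}$ of the monomial $x^iy^l$ in $\eta(\log h)$ satisfies
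$$\|\alpha_{il}\|\le\operatorname{poly}(B)L^{-i}K^{-l}\qquad\text{for }(i,l)\ne(0,0). \tag{5.4}$$

Set $\mathfrak h'=(\ker\eta)^\circ$. This is a Leibman algebra of smaller dimension and of height $\operatorname{poly}(B)$.

Write $V=V(\mathfrak h)$, and define a linear map
$$\chi:V\to\mathbb R[x,y],\qquad\chi(u)=\eta(u^P(x,y)).$$
It annihilates brackets. Using also (L2), we have
$$\chi(u*u')=\chi(u)+\chi(u'),\qquad\ker\chi=V(\mathfrak h'). \tag{5.5}$$

**Step 2: recentre.** Fix any $a'=a+qx_0\in Q$. By (L1), (L3) and (N3), we can write $e^{v(a')}=e^X\gamma$. Here $\gamma\in\Gamma$, both $X$ and $\log\gamma$ lie in $\mathfrak d(\mathfrak h)$, and $|X|\le\operatorname{poly}(B)$. Define $w$ by
$$e^{w(n)}=e^{-X}e^{v(a'+n)}\gamma^{-1}.$$
By (L1), $w$ belongs to the subalgebra $V_0=\{u\in V:u(0)=0\}$.

By (5.5), the polynomial $\chi(w)(qx,y_q+qy)$ differs from $\eta(\log h(x+x_0,y))$ by a constant. Since $x_0$ is an integer in $[L]$, (5.4) shows that its nonconstant coefficients are within $\operatorname{poly}(B)/K$ of integers.

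Undo the substitution, using $0\le y_q<q$. The nonconstant coefficients of $\chi(w)$ are then within $\operatorname{poly}(B)/K$ of $q^{-ds}\mathbb Z$.

To control the constant coefficient, use (2.1):
$$\lambda\big(\chi(w)(0,y)\big)=\eta(\operatorname{diag}w(0))=0.$$
Let $b_1=O(1)$ be a common denominator of $\lambda(y),\dots,\lambda(y^{ds})$. Since $\lambda(1)=1$, it follows that *every* coefficient of $\chi(w)$ is within $\operatorname{poly}(B)/K$ of $(b_1q^{ds})^{-1}\mathbb Z$.

**Step 3: factorise.** Among the coefficient functionals of $\chi|_{V_0}$, choose a maximal linearly independent family $\chi_1,\dots,\chi_\ell$. It may be empty, and $\ell=O(1)$. By Cramer's rule, there are dual vectors $e_1,\dots,e_\ell\in V_0$ whose coordinates are rational, with size and common denominator at most $\operatorname{poly}(B)$. These choices do not depend on $a'$.

By Step 2, we can write $\chi_l(w)=\sigma_l+\rho_l$, where $|\sigma_l|\le\operatorname{poly}(B)/K$ and $\rho_l\in(b_1q^{ds})^{-1}\mathbb Z$. Put
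$$\sigma=\sum_l\sigma_le_l,\qquad\rho=\sum_l\rho_le_l,\qquad w'=(-\sigma)*w*(-\rho).$$
Then $w'\in V_0$, and $\chi_l(w')=0$ for all $l$. By (5.5), $w'\in V(\mathfrak h')$.

The polynomial $\rho$ has no constant term. Its coefficients have a common denominator of size $\operatorname{poly}(B)$ that does not depend on $a'$. By (N1), there is a multiple $q'\le\operatorname{poly}(B)$ of $q$, also independent of $a'$, such that $e^{\rho(n)}\in\Gamma$ whenever $q'\mid n$.

Set $L'=K^{1/(2s)}=L^{1/(4ds)}$. For $n\in q'[\pm2L']$ we have
$$e^{v(a'+n)}\Gamma=e^Xe^{\sigma(n)}e^{w'(n)}\Gamma,\qquad|\sigma(n)|\le\operatorname{poly}(B)K^{-1/2}.$$
Put $F'(z)=F(e^Xz)$ and $v'(n)=w'(n-a')$. Then $v'\in V(\mathfrak h')$ by (L1). By (N2), $F'$ is $\operatorname{poly}(B)$-Lipschitz, and
$$|F(e^{v(n)}\Gamma)-F'(e^{v'(n)}\Gamma)|\le\operatorname{poly}(B)K^{-1/2}\le\tau$$
for all $n\in(a'+q'[L'])^+$. This set is contained in $Q^+$.

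**Step 4: choose the centre.** The construction works for every $a'\in Q$, with the same $q'$ and $L'$. By (5.2), some $a'$ satisfies
$$\mathbb E_{a'+q'[L']}\phi\ge\mathbb E_Q\phi-\tau.$$
This choice supplies the data for the next stage. ∎

## 6. Proof of Theorem 1

From now on, take $s=m-1\ge1$, where $m$ comes from Theorem C. Regard $A$ as a subset of $\mathbb Z$. For $f:\mathbb Z\to[0,1]$, define
$$\phi_f=1_A-(1_A-f)^2=2f1_A-f^2,\qquad\mathcal E(Q,f)=\mathbb E_Q\phi_f.$$
Then $|\phi_f|\le1$, and
$$\mathcal E(Q,f)\le\min(1,\,2\mathbb E_Qf). \tag{6.1}$$

**Lemma 6.1.** *For $0<\varepsilon\le1/10$ there is an integer $M_0$, with $1/\varepsilon\le M_0\le\exp(\log^C(1/\varepsilon))$, having the following property. Suppose that $Q$ is a window with $L\ge(qM_0)^C$, that $f:\mathbb Z\to[0,1]$, and that*
$$|\Lambda_Q(1_A)-\Lambda_Q(f)|\ge t\varepsilon.$$
*Then there are $\psi\in\mathcal N_s(M_0)$ and a window $Q'$, with $q'\ll q^d$ and $L'\ge L^{1/(4d)}$, such that the truncation $f'$ of $f+\psi/M_0$ to $[0,1]$ satisfies*
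$$\mathcal E(Q',f')\ge\mathcal E(Q,f)+\tfrac12M_0^{-3}.$$

*Proof.* By telescoping, $|\Lambda_Q(f_1,\dots,f_t)|\ge\varepsilon$ for some 1-bounded real functions, one of which is $1_A-f$.

Rescale $Q$ to $[L]$, which replaces the $P_i$ by the polynomials $R_i$ in (5.1). Restricting all the rescaled functions to $[L]$ changes the average by $O(q^dL^{-1/2})\le\varepsilon/2$. Put $g(n)=(1_A-f)(a+qn)1_{[L]}(n)$. Theorem C gives
$$\|g\|_{I_1,\dots,I_m}^{2^m}\ge\varepsilon^{O(1)}L.$$

**Passing to a common step.** Let $b_2$ be the product of the absolute values of the leading coefficients of the $P_i-P_j$, for $i<j$. Every leading coefficient of an $R_i-R_j$ divides $q_*=b_2q^{d-1}$.

Put $J=\lceil K^{1/2}\rceil$ and $I=q_*[J]$. Each $I_l$ is a progression of length at least $K$ whose step divides $q_*$. Writing $\mu_I$ for the uniform probability measure on $I$, we therefore have
$$\|\mu_{I_l}*\mu_I-\mu_{I_l}\|_1\ll q_*J/K,$$
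where $*$ now denotes convolution. By Young's inequality, every 1-bounded $g_1$ supported on at most $L$ points satisfies
$$\|\mu_{I_l}*g_1\|_2^2\le\|\mu_I*g_1\|_2^2+O(Lq_*J/K).$$
The $2^m$-th power of the box norm is an average of such squared norms, for any chosen index $l$. We may thus replace the $I_l$ by $I$ one at a time, obtaining
$$\|g\|_{I,\dots,I}^{2^m}\ge\varepsilon^{O(1)}L. \tag{6.2}$$

**Passing to local Gowers norms.** For fixed $x$, the summand in (6.2) involves only the function $g_x(n)=g(x+q_*n)$ on $[mJ]$. We claim that this summand is $O(\|g_x\|_{U^m[mJ]}^{2^m})$.

Extend $g_x$ by zero to a cyclic group of order $2^mmJ$. The sum over any one pair $n_l^0,n_l^1$ is a square, so we may enlarge the ranges of all the other variables to the whole group. Doing this for $l=1$ and then for $l=2$ proves the claim.

Discard the $O(q_*J)$ values of $x$ near the endpoints of $[L]$, and put $q'=qq_*$ and $L'=mJ$. For a proportion at least $\varepsilon^{O(1)}$ of the points $a'\in Q$, we get
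$$\|(1_A-f)(a'+q'\,\cdot)\|_{U^m[L']}\ge\varepsilon^{O(1)}.$$

**Gaining energy.** Choose $M_0$ large enough that this proportion is at least $1/M_0$ and Theorem A applies with parameter $M_0$. For each such $a'$, an affine change of variable gives $\psi_{a'}\in\mathcal N_s(M_0)$ with
$$\mathbb E_{a'+q'[L']}(1_A-f)\psi_{a'}\ge1/M_0.$$
Adding $\psi_{a'}/M_0$ to $f$ decreases the mean of $(1_A-f)^2$ on this window by at least $M_0^{-2}$. Truncation to $[0,1]$ can only decrease it further. For all other $a'$, take $\psi_{a'}=0$.

By (5.2), the new energy, averaged over $a'\in Q$, is at least
$$\mathcal E(Q,f)+M_0^{-3}-O(q'L'/L).$$
The error is at most $\frac12M_0^{-3}$, so some $a'$ has the required property. ∎

*Proof of Theorem 1.* Set $\varepsilon=\kappa(\delta^2/4)/(4t)$, and take $M_0$ from Lemma 6.1. Put $M=10M_0^4$, and take $E=\exp(M^C)$ from Proposition 5.1, with $C$ large. Note that $1/M\le\varepsilon\le\delta^2/(16t)$.

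Start with $Q=[N]$ and $f=\delta$, so that $\mathcal E(Q,f)\ge\delta^2$. Repeat the following round.

1. Apply Proposition 5.1 with $\phi=\phi_f$, and replace $Q$ by the resulting window.
2. If $|\Lambda_Q(1_A)-\Lambda_Q(f)|<t\varepsilon$, stop. Otherwise, replace $(Q,f)$ by the pair given by Lemma 6.1.

Every completed round increases the energy by at least
$$\tfrac12M_0^{-3}-1/M\ge\tfrac14M_0^{-3}.$$
By (6.1), the process stops within $4M_0^3$ rounds, provided that the hypotheses hold for that long.

**The hypotheses hold.** By (2.2), $f$ stays in $\mathcal N_s(M)$ during these rounds. The window is replaced at most $M$ times, and each replacement satisfies $2q'\le(2q)^E$ and $L'\ge L^{1/E}$. The condition $L\ge(2q)^E$ suffices for both operations. It holds throughout if
$$\log N\ge E^{2M+1}. \tag{6.3}$$
From the definitions of $\kappa$ and $M_0$,
$$M\le\exp\exp\big(\log^{O(1)}(1/\delta)\big).$$
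Since $E^{2M+1}=\exp(M^{O(1)})$, the hypothesis $N\ge\exp_4(\log^C(1/\delta))$ implies (6.3) for a sufficiently large $C$.

**The final window.** When the process stops, $\mathcal E(Q,f)\ge\delta^2-1/M$. By (6.1),
$$\mathbb E_Qf\ge\delta^2/4+1/M.$$
Conclusion 2 of Proposition 5.1 gives $\Lambda_Q(f)\ge4t\varepsilon-1/M\ge3t\varepsilon$. The stopping rule then gives
$$\Lambda_Q(1_A)\ge2t\varepsilon.$$

At most $dt^2$ values of $y$ make two terms of (1.1) coincide. They contribute $O(1/K)$ to this average, which is less than $\varepsilon$ because $K\ge2^{E/(2d)}$. Hence $A$ contains a progression (1.1) with $y\ge1$ and distinct terms. ∎
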